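\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\res}{\mathsf{r}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Quantitative hydrodynamics for the non-gradient Ginzburg--Landau model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
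The Ginzburg--Landau model with a configuration-dependent mobility is the system for which Varadhan devised the non-gradient method. His proof of the hydrodynamic limit relies on compactness and gives no error estimate. In this article we show that, for a uniformly convex potential and in any dimension, the empirical density converges to the solution of the nonlinear diffusion equation at an algebraic rate, uniformly in time. The initial law only needs to have an entropy proportional to the volume, and no smoothness is required of the profile or of the diffusion coefficient. We first build local correctors by a geometrically convergent iteration, based on a scale-invariant estimate for conditional expectations. We then bound the closure error by the entropy dissipation. We also obtain an algebraic rate in Varadhan's variational formula, uniformly in the density, and the H\"older continuity of the effective mobility.
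\end{abstract}

\section{Motivation}

A hydrodynamic limit states that the density of a conserved quantity in a large stochastic system follows a closed deterministic equation. One would like to identify this equation, and to know how accurate it is for a system of given size. The difficulty of both questions depends on whether or not the microscopic current is a discrete gradient.

\subsection{Error estimates for gradient systems}

Consider real spins $\eta=(\eta_x)$ indexed by the torus $\T_N=(\Z/N\Z)^d$, $d\ge1$, and the product measure $\mu=\bigotimes_x e^{-V(\eta_x)}d\eta_x$, where $\int e^{-V}=1$. Throughout the article we assume that
\[
\textbf{[H1]}\qquad V\in C^2(\R),\qquad 0<c_-\le V''\le c_+<\infty .
\]
Let $\mu_u$ be the probability measure proportional to $e^{\lambda(u)s-V(s)}ds$, where the chemical potential $\lambda(u)$ is chosen so that the mean is $u$. We use the same symbol for products of this measure, and write $\E_u$ for the expectation.

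The bond $b=(x,i)$ joins $x$ to $x+e_i$. We set
\[
D_b=\partial_{x+e_i}-\partial_x,\qquad D_b^*=-D_b+V'(\eta_{x+e_i})-V'(\eta_x),
\]
where $\partial_x=\partial/\partial\eta_x$. The operator $D_b^*$ is the adjoint of $D_b$ for $\mu$ and for every $\mu_u$. The Ginzburg--Landau dynamics is the diffusion $(\eta_t)$ with generator
\begin{equation}\label{eq:gen}
-N^2\sum_b D_b^*\,a_b(\eta)\,D_b .
\end{equation}
It is reversible for $\mu$ and conserves $\sum_x\eta_x$. Writing $\tau_xF(\eta)=F(\eta_{x+\cdot})$, we assume that the mobilities satisfy
\[
\textbf{[H2]}\qquad
\begin{array}{l}
a_{(x,i)}=\tau_xa_i,\text{ where $a_i$ is a $C^2$ function of finitely many spins,}\\
\text{with bounded first and second derivatives, and } 0<a_-\le a_i\le a_+;\\
\text{if $d\ge2$, the family $(a_b)$ is invariant under the symmetries of $\Z^d$.}
\end{array}
\]

When $a\equiv1$, the mean current through a bond is the discrete gradient of $-V'(\eta_x)$. Guo, Papanicolaou and Varadhan \cite{GPV} showed that the density then follows $\partial_t\rho=\Delta\lambda(\rho)$. This gradient case is now well understood quantitatively: see the two-scale approach of Grunewald, Otto, Villani and Westdickenberg \cite{GOVW}, the explicit rates of Dizdar, Menz, Otto and Wu \cite{DMOW}, and the work of Armstrong and Dario \cite{AD} on the related interface model.

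\subsection{Error estimates for non-gradient systems}

For a general mobility the current is not a gradient, and its equilibrium average no longer determines the macroscopic equation. One has to know the first correction to local equilibrium. Varadhan \cite{V} solved this closure problem in dimension one (see also Quastel \cite{Q} and the book \cite{KL}). The limit is
\begin{equation}\label{eq:pde}
\partial_t\rho=\Delta\Phi(\rho),\qquad \Phi(u)=\int_0^u m(s)\,\lambda'(s)\,ds ,
\end{equation}
and the effective mobility is given by
\begin{equation}\label{eq:m}
m(u)=\inf_F\ \sum_{j=1}^d\E_u\Big[a_j\Big(\delta_{1j}+D_{(0,j)}\sum_{x\in\Z^d}\tau_xF\Big)^2\Big],
\end{equation}
where $F$ runs over smooth functions of finitely many spins. The central step is a characterization of closed forms, obtained by weak compactness. It gives no information on the range of an almost optimal $F$, and hence no rate. The same is true of the extensions of the method, such as \cite{FUY,VY}.

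Rates have been obtained recently for two other non-gradient systems, by adapting the renormalization scheme of Armstrong and Smart \cite{AS}. Giunti, Gu and Mourrat \cite{GGM} proved algebraic convergence of the finite-volume diffusion matrices for particles in the continuum with a Poisson invariant measure, and equilibrium fluctuations were then quantified in \cite{GMN}. The closest result to ours is that of Funaki, Gu and Wang \cite{FGW} for the exclusion process with speed change. Combining homogenization with the relative entropy method of \cite{FUY}, they obtain an algebraic rate in the hydrodynamic limit, for smooth profiles and on bounded time intervals.

To our knowledge, no rate was known for Varadhan's model itself. Its spins are continuous and unbounded. Estimates must therefore be uniform over a non-compact set of densities, and correctors, which are naturally controlled in $L^2$, must be replaced by Lipschitz ones before they can be used out of equilibrium.

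\subsection{Statement of the main results and outline}

We identify a configuration with the step function on $\T^d=\R^d/\Z^d$ equal to $\eta_x$ on $x/N+[0,1/N)^d$, and we use the norm
\[
\|h\|_{-1}^2=|\hat h(0)|^2+\sum_{p\in\Z^d\setminus\{0\}}\frac{|\hat h(p)|^2}{4\pi^2|p|^2}.
\]
Our main result, Proposition~\ref{prop:main}, is that there is $\kappa>0$ such that
\[
\sup_{t\ge0}\ \E\|\eta_t-\rho_t\|_{-1}\le C\big(\E\|\eta_0-\rho_0\|_{-1}+N^{-\kappa}\big)
\]
for every $\rho_0\in L^2(\T^d)$ and every initial law whose entropy is $O(N^d)$. We also show that restricting \eqref{eq:m} to functions of range $\ell$ changes the infimum by at most a negative power of $\ell$, uniformly in $u$, and that $m$ is H\"older continuous (Corollary~\ref{cor:m}). The exponents we obtain are small, and we do not expect them to be optimal.

The article is organized as follows. In Section~\ref{sec:corr} we construct the correctors. The main step is that any centred local function is, up to a small fraction of its norm, the sum of a local gradient and a local divergence-free term, with a range which is only a \emph{fixed multiple} of the original one. To prove it we use the Witten Laplacian, as in Helffer and Sj\"ostrand \cite{HS} and Naddaf and Spencer \cite{NS}, and an energy estimate on nested boxes. This estimate is related to an argument of Holley and Stroock \cite{HoS}, and to the use of conditional expectations as cut-off functions in \cite{GGM}. We then run the classical iteration around a constant reference medium (see e.g.\ \cite{MS}). The residual decays geometrically while the range grows geometrically, which gives an algebraic rate.

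Section~\ref{sec:error} is devoted to the dynamics. We control the conditional laws given block averages by logarithmic Sobolev and Talagrand inequalities, and pay for the error with the entropy dissipation, which is integrable over all times. This technique is that of \cite{GOVW} and of Legoll and Leli\`evre \cite{LL}. We conclude by an $H^{-1}$ stability argument, as in \cite{CY,FS}.

\section{A local construction of the correctors}\label{sec:corr}

\subsection{Notation}

Constants $c,C>0$, including exponents, may change from line to line. They never depend on $u$, $N$ or $t$, and $A\lesssim B$ means $A\le CB$. We set $\Lambda_r=\{-r,\dots,r\}^d$.

We shall use the following standard facts (see \cite{BGL}). A measure $e^{-W}$ on a Euclidean space with $\nabla^2W\ge c_-$ satisfies the Poincar\'e, logarithmic Sobolev and Talagrand inequalities, with constants depending only on $c_-$. This applies to $\mu_u$, and to the canonical measure $\mu_{\Lambda,y}$, which is $\mu_u$ on $\R^\Lambda$ conditioned to have average $y$ and does not depend on $u$. In particular $\mu_u$ has Gaussian tails around $u$, uniformly in $u$. Moreover
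\begin{equation}\label{eq:basic}
c_-\le\lambda'\le c_+,\qquad \E_uV'=\lambda(u),\qquad \mathrm{Var}_u(V')\le c_+,\qquad |V'(s)-\lambda(u)|\lesssim1+|s-u| .
\end{equation}
By Pinsker's inequality, the total variation distance between $\mu_u$ and $\mu_{u'}$ on $\R^\Lambda$ is at most $C|\Lambda|^{1/2}|u-u'|$.

In the rest of this section the spins are indexed by $\Z^d$ and $u$ is fixed. We write $\E=\E_u$ and $\lambda=\lambda(u)$, and $\E_r$ is the conditional expectation given the spins in $\Lambda_r$. A function has \emph{range} $r$ if it depends only on these spins. It is \emph{smooth} if it has finite range and is bounded together with all its derivatives.

A \emph{field} is a family $h=(h_b)$ of $L^2$ functions indexed by bonds. It has range $r$ if its components have range $r$ and vanish unless $b\subset\Lambda_r$. A \emph{germ} is a vector $v=(v_1,\dots,v_d)$ of $L^2$ functions, and we write $v_{(x,i)}=\tau_xv_i$. Fields and germs carry their natural $L^2$ scalar products $(\cdot,\cdot)$ and norms $\|\cdot\|$, and $a$ acts on them componentwise. To a field $h$ of finite range we associate the germ
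\[
(Sh)_i=\sum_x\tau_{-x}h_{(x,i)} .
\]
In particular $(SDF)_i=D_{(0,i)}\sum_x\tau_xF$ is the expression which appears in \eqref{eq:m}.

\begin{defi}
A cycle is a field $J$ of finite range such that $(J,DG)=0$ for every smooth $G$, and hence for every $G\in H^1(\mu_u)$ of finite range.
\end{defi}

If $F\in H^1(\mu_u)$ has finite range and $J$ is a cycle, then
\begin{equation}\label{eq:orth}
(SDF,SJ)=\sum_x(D\tau_xF,J)=0,\qquad \E\,SDF=0,\qquad \E\,SJ=0 .
\end{equation}
The second identity is a telescopic sum, and the third follows by taking $G=\sum_{x\in\Lambda_r}x_i\eta_x$ with $r$ large.

Let $\mathcal G$ be the closure of the germs $SDF$, and let $\xi^i$ minimize $(\xi,a\xi)$ over $e_i+\mathcal G$. Then $a\xi^i\perp\mathcal G$, so that $(\E\,a\xi^i)_j=(\xi^j,a\xi^i)$. By the symmetry in \textbf{[H2]} this matrix commutes with signed permutations, and is therefore scalar. Thus
\begin{equation}\label{eq:xi}
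\E\,a\xi^i=m(u)e_i,\qquad a_-\le m(u)\le a_+ .
\end{equation}

\subsection{A scale-invariant decomposition}

Let $\nabla_i=\tau_{e_i}-1$, and for a germ $v$ set $\dive v=\sum_i\nabla_i^*v_i$ and $\curl_{ij}v=\nabla_iv_j-\nabla_jv_i$. We introduce the bounded operators
\[
B_0v=\big(\dive v,\ (\curl_{ij}v)_{i<j}\big),\qquad
Bv=\big(\sqrt{V''(\eta_0)}\,\dive v,\ (\curl_{ij}v)_{i<j}\big).
\]
Since the translations are commuting unitary operators,
\begin{equation}\label{eq:divcurl}
\|B_0v\|^2=\sum_i\|\nabla_iv\|^2 .
\end{equation}
For a smooth germ we define
\[
\cA v=\sum_bD_b^*D_bv+B^*Bv .
\]

\begin{lemma}\label{lem:hodge}
Let $v$ be a smooth germ of range $L\ge1$. Then $\cA v=SDF+SJ$, where $F\in H^1(\mu_u)$ has range $L$, $J$ is a cycle of range $L+1$, and
\[
\|F\|+\|DF\|+\|J\|\lesssim L^C\big(\|\cA v\|+\|v\|\big).
\]
\end{lemma}

\begin{proof}
Let $U=\sum_xV(\eta_x)$, so that $D_bD_c^*=D_c^*D_b+D_bD_cU$. Take $F=\sum_iD_{(0,i)}^*v_i$. Then
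\[
(SDF)_i=\sum_cD_{(0,i)}D_c^*v_c=\sum_cD_c^*D_{(0,i)}v_c+\nabla_i\big(V''(\eta_0)\dive v\big).
\]
We add two families of cycles. First, given two bonds $b,c$ and a smooth function $\omega$, the field equal to $D_c^*\omega$ on $b$ plus the field equal to $-D_b^*\omega$ on $c$ is a cycle, because $D_b$ and $D_c$ commute. We sum these cycles over $b=(0,i)$, $1\le i\le d$, and over all $c$, with $\omega=D_cv_i$. The $i$-th component of the resulting germ is
\[
\sum_cD_c^*D_cv_i-\sum_cD_c^*D_{(0,i)}v_c .
\]
Second, the field equal to $\omega$ on $(0,i)$ and $(e_i,j)$, and to $-\omega$ on $(e_j,i)$ and $(0,j)$, is a cycle, because the corresponding signed sum of the $D_b$ vanishes. Its germ is $\curl_{ij}^*\omega$. We sum these over $i<j$ with $\omega=\curl_{ij}v$. If $J$ is the sum of all these cycles, then $SDF+SJ=\cA v$.

For the bound, the commutation relation and the convexity of $V$ give
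\[
\sum_{b,c}\|D_bD_cv\|^2\le\Big\|\sum_bD_b^*D_bv\Big\|^2\lesssim\|\cA v\|^2+\|v\|^2,
\qquad \|D_b^*\omega\|^2\le\|D_b\omega\|^2+2c_+\|\omega\|^2 .
\]
Also $\sum_b\|D_bv\|^2\le(v,\cA v)$. Since $F$, $DF$ and $J$ consist of at most $CL^C$ terms, each controlled by these quantities, the result follows.
\end{proof}

The next lemma is the core of the argument. What matters is that the error depends only on the ratio $R/L$.

\begin{lemma}\label{lem:key}
Let $f$ be a germ of range $R\ge1$ with $\E f=0$, and let $L\ge8R$. There is a smooth germ $v$ of range $L$ such that
\[
\|f-\cA v\|+L^{-2}\|v\|\lesssim(R/L)^{1/3}\|f\| .
\]
\end{lemma}

\begin{proof}
We must bound the distance from $(f,0)$ to the space of pairs $(\cA v,L^{-2}v)$. By duality it is enough to show that $|(f,z)|\lesssim(R/L)^{1/3}\|f\|$ whenever $\|z\|^2+\|z'\|^2\le1$ and
\begin{equation}\label{eq:dual}
(z,\cA v)=-L^{-2}(z',v)\quad\text{for all smooth $v$ of range $L$.}
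\end{equation}
We write $z^r=\E_rz$.

\emph{Step 1: regularity.} Fix $1\le r\le L$. A boundary bond $c$ joins a site $x\in\Lambda_r$ to a site $y\notin\Lambda_r$. If $v$ has range $r$, then
\[
D_c^*D_cv=\partial_x^*\partial_xv-(V'(\eta_y)-\lambda)\,\partial_xv,\qquad\partial_x^*=-\partial_x+V'(\eta_x)-\lambda .
\]
Set $h_c=\E_r[(V'(\eta_y)-\lambda)z]$. Distinct boundary bonds have distinct endpoints $y$, and the variables $V'(\eta_y)-\lambda$ are centred and independent of each other and of the spins in $\Lambda_r$. By Bessel's inequality,
\begin{equation}\label{eq:bessel}
\sum_c\|h_c\|^2\le c_+\big(\|z^{r+1}\|^2-\|z^r\|^2\big).
\end{equation}
With $\mathcal L_r=\sum_{b\subset\Lambda_r}D_b^*D_b+\sum_c\partial_x^*\partial_x$, equation \eqref{eq:dual} gives
\[
(z^r,\mathcal L_rv)=\sum_c(h_c,\partial_xv)-(Bz,Bv)-L^{-2}(z',v).
\]
The right-hand side is continuous for the $H^1$ norm of $v$. The operator $\mathcal L_r$ is a symmetric diffusion operator on $\R^{\Lambda_r}$ with a constant non-degenerate diffusion matrix, so it is essentially self-adjoint on $C_c^\infty$. The Lax--Milgram solution of the above equation, with $\mathcal L_r+1$ on the left and $(z^r,v)$ added on the right, thus coincides with $z^r$. Hence $z^r\in H^1$, and we may take $v=z^r$:
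\begin{equation}\label{eq:energy}
\sum_{b\subset\Lambda_r}\|D_bz^r\|^2+\sum_c(\partial_xz^r-h_c,\partial_xz^r)+(Bz,Bz^r)\le L^{-2}.
\end{equation}

\emph{Step 2: an estimate on nested boxes.} Let
\[
e(r)=\sum_{b\subset\Lambda_r}\|D_bz^r\|^2+\|\E_rBz\|^2,\qquad1\le r\le L .
\]
By \eqref{eq:bessel} and \eqref{eq:energy}, $e(r)\lesssim1$. Each term of $e(r)$ is non-decreasing in $r$, since $D_bz^r=\E_rD_bz^{r+1}$ for $b\subset\Lambda_r$.

Let now $2\le r\le L-1$. An integration by parts shows that $g_c=\partial_xz^r-h_c$ is equal to $\pm\E_rD_cz^{r+1}$. Therefore
\[
\sum_c\|g_c\|^2\le e(r+1)-e(r),\qquad(g_c,\partial_xz^r)\ge-\|g_c\|\,\|h_c\| .
\]
The operator $B$ only involves unit translations. Consequently $Bz^r$ has range $r+1$, $Bz^{r-2}$ has range $r-1$, and $\E_{r-1}Bz^r=\E_{r-1}Bz$. This gives
\[
(Bz,Bz^r)\ge\|\E_{r-1}Bz\|^2-C\,\|(\E_{r+1}-\E_{r-1})Bz\|\ \|z^r-z^{r-2}\| .
\]
Set $p(r)=\|z^{r+1}\|^2-\|z^{r-2}\|^2$, so that $\sum_rp(r)\le3$. Inserting these bounds in \eqref{eq:energy}, we obtain
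\[
e(r-1)\le C\big(e(r+1)-e(r-1)\big)^{1/2}p(r)^{1/2}+L^{-2},
\]
and, by Young's inequality,
\[
(L-r)\,e(r-1)\le\tfrac1{16}(L-r)^2\big(e(r+1)-e(r-1)\big)+Cp(r)+L^{-1}.
\]
We sum over $2\le r\le L-1$, and write $\Sigma=\sum_{s=1}^{L-2}(L-s)e(s)$. The left-hand side is at least $\Sigma/2$. After a summation by parts, the right-hand side is at most $\Sigma/4+e(L-1)+e(L)+C$. Thus $\Sigma\lesssim1$, and since $e$ is non-decreasing,
\begin{equation}\label{eq:cacc}
\|\E_rB_0z\|^2\lesssim e(r)\lesssim L^{-2}\qquad\text{for }1\le r\le L/2 .
\end{equation}

\emph{Step 3: conclusion.} Let $T$ be the average of $\E_r$ over the integers $r\in[L/4,L/2]$. For $y=\pm e_i$, the boxes $\Lambda_r$ and $\Lambda_r-y$ both lie between $\Lambda_{r-1}$ and $\Lambda_{r+1}$. Hence $(\E_r-\tau_{-y}\E_r\tau_y)z$ belongs to the image of $\E_{r+1}-\E_{r-1}$, and its norm is at most $2\|z^{r+1}-z^{r-1}\|$. These terms are orthogonal for $|r-r'|\ge2$, so that $\|\tau_yTz-T\tau_yz\|\lesssim1/L$. Together with \eqref{eq:divcurl} and \eqref{eq:cacc}, this yields $\|\nabla_iTz\|\lesssim1/L$.

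We have $Tf=f$. Moreover $\tau_yf$ and $\tau_{y'}f$ are orthogonal when $|y-y'|_\infty>2R$. For any integer $s\ge R$ we infer that
\[
|(f,z)|=|(f,Tz)|\le\Big\|\frac1{|\Lambda_s|}\sum_{y\in\Lambda_s}\tau_yf\Big\|+C\frac sL\|f\|\lesssim\Big(\Big(\frac Rs\Big)^{1/2}+\frac sL\Big)\|f\| .
\]
It remains to choose $s=\lceil R^{1/3}L^{2/3}\rceil$.
\end{proof}

\subsection{Correctors of finite range}

We can now solve the cell problem with an algebraic error.

\begin{proposition}\label{prop:germ}
There is $\alpha_0>0$ with the following property. For every $u$, $i$ and $R\ge1$, there exist $F\in H^1(\mu_u)$ and a cycle $J$, both of range $R$, such that $\|F\|+\|DF\|+\|J\|\lesssim R^C$ and
\[
\|a(e_i+SDF)-m(u)e_i-SJ\|\lesssim R^{-\alpha_0}.
\]
\end{proposition}

\begin{proof}
Fix $\epsilon>0$ such that $\theta=(1-a_-/a_+)(1+\epsilon)+\epsilon<1$. Let $M\ge8$ be an integer such that Lemma~\ref{lem:key} with $L=MR$ gives an error at most $\epsilon\|f\|$. Let $R_0\ge1$ be the range of the $a_j$, and $R_n=(3M)^nR_0$. We construct functions $F_n$, cycles $J_n$ and vectors $q_n\in\R^d$, starting from zero, such that $F_n$, $J_n$ and the residual
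\[
\res_n=a(e_i+SDF_n)-q_n-SJ_n
\]
have range $R_n$.

We apply Lemmas~\ref{lem:key} and~\ref{lem:hodge} to $\res_n-\E\res_n$, with $L=MR_n$. This gives
\[
\res_n=\E\res_n+SDF'+SJ'+\res',\qquad\|\res'\|\le\epsilon\|\res_n\|,\qquad\|F'\|+\|DF'\|+\|J'\|\lesssim R_{n+1}^C\|\res_n\| .
\]
By the orthogonality \eqref{eq:orth}, $\|SDF'\|\le(1+\epsilon)\|\res_n\|$. Set
\[
F_{n+1}=F_n-F'/a_+,\qquad J_{n+1}=J_n+J',\qquad q_{n+1}=q_n+\E\res_n .
\]
Then $\res_{n+1}=(1-a/a_+)SDF'+\res'$. This germ has range $2L+1\le R_{n+1}$, and $\|\res_{n+1}\|\le\theta\|\res_n\|$. Hence $\|\res_n\|\lesssim\theta^n\lesssim R_n^{-\alpha_0}$ for some $\alpha_0>0$. Summing the increments, we also get $\|F_n\|+\|DF_n\|+\|J_n\|\lesssim R_n^C$.

We next identify $q_n$. The germ $g=e_i+SDF_n-\xi^i$ belongs to $\mathcal G$, so it is orthogonal to $a\xi^i$, to $q_n$ and to $SJ_n$. Thus $(g,ag)=(g,\res_n)$ and $\|g\|\lesssim\|\res_n\|$. Taking the expectation of $\res_n$ and using \eqref{eq:xi}, we find $|q_n-m(u)e_i|\lesssim\|\res_n\|$. We conclude by taking the largest $n$ with $R_n\le R$. If $R<R_0$, the choice $F=0$, $J=0$ is enough.
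\end{proof}

\subsection{Lipschitz correctors in a box}

Out of equilibrium, $L^2$ bounds on $F$ are not sufficient. Let $\cB$ be the set of bonds contained in $\Lambda_\ell$, and let $\beta\asymp\ell^d$ be the number of those with a given direction. We denote by $\mathbf e^i$ the field equal to $1$ on the bonds of $\cB$ with direction $i$, and to $0$ elsewhere.

\begin{proposition}\label{prop:box}
There is $\alpha>0$ with the following property. For every $u$, $i$ and $\ell\ge R_0$, there exist a smooth $F$ of range $\ell-1$ and a cycle $J$ of range $\ell$ such that $\sup|F|+\sup|DF|\lesssim\ell^C$ and such that the field
\[
\Theta=a(\mathbf e^i+DF)-m(u)\mathbf e^i
\]
satisfies $\|\Theta-J\|^2\lesssim\ell^{d-\alpha}$.
\end{proposition}

\begin{proof}
We may assume that $\ell$ is large. Let $F'$ and $J'$ be given by Proposition~\ref{prop:germ}. Let $F_0$ and $J$ be the sums of their translates by the vectors $x\in\Lambda_{\ell-R-1}$, and set
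\[
\res=a(\mathbf e^i+DF_0)-m(u)\mathbf e^i-J .
\]
On the bonds contained in $\Lambda_{\ell-2R-2}$, $\res$ is a translate of the residual of Proposition~\ref{prop:germ}. Hence $\|\res\|^2\lesssim\ell^dR^{-2\alpha_0}+R^C\ell^{d-1}$. Choosing for $R$ a small power of $\ell$, we get $\|\res\|^2\lesssim\ell^{d-\alpha}$ for some $\alpha\in(0,1/2]$, and $\|F_0\|\lesssim\ell^C$.

For $G\in H^1(\mu_u)$ of range $\ell-1$, let $\cN(G)=\|\sqrt a\,(\mathbf e^i+DG)\|$. We have $(\mathbf e^i,DG)=0$ by telescoping, and $(J,DG)=(J,\mathbf e^i)=0$. Consequently
\begin{equation}\label{eq:N0}
\cN(F_0)^2=m(u)\beta+(\res,\mathbf e^i+DF_0),
\end{equation}
which shows that $\cN(F_0)\lesssim\ell^{d/2}$, and
\begin{equation}\label{eq:N1}
\|\sqrt a\,D(G-F_0)\|^2=\cN(G)^2-\cN(F_0)^2-2\big(\res,D(G-F_0)\big).
\end{equation}
We regularize $F_0$ in three steps, each of which increases $\cN$ by at most a constant.

First, let $F_1=\max(-A,\min(F_0,A))$. Then $\cN(F_1)\le\cN(F_0)+C\ell^{d/2}\mu_u(|F_0|>A)^{1/2}$. By Chebyshev's inequality, the last term is bounded if $A$ is a large enough power of $\ell$.

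Second, let $O_k$ be the event that $|\eta_x-u|\le k\ell$ for all $x\in\Lambda_{\ell-1}$, so that $\mu_u(O_1^c)\lesssim\ell^de^{-c\ell^2}$. Let $\varphi$ be a $1$-Lipschitz function of range $\ell-1$ with values in $[0,1]$, equal to $1$ on $O_1$ and to $0$ outside $O_2$. For $F_2=\varphi F_1$ we have
\[
\mathbf e^i+DF_2=\varphi\,(\mathbf e^i+DF_1)+(1-\varphi)\mathbf e^i+F_1D\varphi .
\]
The last two terms are bounded by $C\ell^C$ and vanish on $O_1$. Hence $\cN(F_2)\le\cN(F_1)+C$.

Third, let $F$ be the convolution of $F_2$, in the spins of $\Lambda_{\ell-1}$, with a product mollifier supported in a cube of radius $s=\ell^{-2d-1}$. Then $F$ is smooth, $|F|\le A$ and $|D_bF|\lesssim A/s$. On $O_4$, by \eqref{eq:basic} and \textbf{[H2]}, the logarithm of $a_b$ times the density of $\mu_u$ is $C\ell$-Lipschitz in each of these spins. A shift in the support of the mollifier thus changes this weight on $O_3$ by a factor at most $1+C\ell^{-d}$. Since $DF=0$ outside $O_3$, Jensen's inequality gives
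\[
\cN(F)^2\le(1+C\ell^{-d})\,\cN(F_2)^2+C\ell^d\mu_u(O_3^c)\le\cN(F_2)^2+C .
\]

Altogether, $\cN(F)^2-\cN(F_0)^2\lesssim\ell^{d/2}\le\ell^{d-\alpha}$. By \eqref{eq:N1}, $\|D(F-F_0)\|^2\lesssim\ell^{d-\alpha}$. Since $\Theta-J=\res+aD(F-F_0)$, the proof is complete.
\end{proof}

\begin{coro}\label{cor:m}
Uniformly in $u$, the infimum \eqref{eq:m} restricted to functions of range $\ell$ is at most $m(u)+C\ell^{-\alpha/2}$. Moreover, there is $\gamma\in(0,1]$ such that $|m(u)-m(u')|\lesssim|u-u'|^\gamma$ for all $u,u'$.
\end{coro}

\begin{proof}
Let $F$ be given by Proposition~\ref{prop:box} with $i=1$. As in \eqref{eq:N0}, $\cN(F)^2\le\beta\,(m(u)+C\ell^{-\alpha/2})$. Each component of $e_1+SDF/\beta$ is an average of $\beta$ translated components of $\mathbf e^1+DF$. By Jensen's inequality, the functional \eqref{eq:m} evaluated at $F/\beta$ is at most $\cN(F)^2/\beta$, which is the first claim.

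We now use the same $F$ at the density $u'$. The integrand of $\cN(F)^2$ has range $2\ell$ and is bounded by $C\ell^C$. The total variation bound then gives $m(u')\le m(u)+C\ell^{-\alpha/2}+C\ell^C|u-u'|$. We optimize over $\ell$, exchange $u$ and $u'$, and recall that $m$ is bounded.
\end{proof}

\section{Error estimation in the hydrodynamic limit}\label{sec:error}

\subsection{The main estimate}

By \eqref{eq:basic} and \eqref{eq:xi}, $a_-c_-\le\Phi'\le a_+c_+$. For $\rho_0\in L^2(\T^d)$, equation \eqref{eq:pde} therefore has a unique weak solution $\rho$ (see \cite{Br}). It conserves the mass and satisfies
\begin{equation}\label{eq:rho}
\sup_{t\ge0}\|\rho_t\|_{L^2}^2+\int_0^\infty\|\nabla\rho_t\|_{L^2}^2\,dt\lesssim\|\rho_0\|_{L^2}^2 .
\end{equation}
We denote by $f_t\,\mu$ the law of the process \eqref{eq:gen} at time $t$, and by $H(\cdot|\cdot)$ the relative entropy.

\begin{proposition}\label{prop:main}
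Assume \textbf{[H1]}, \textbf{[H2]} and
\[
\textbf{[H3]}\qquad H(f_0\mu\,|\,\mu)\le C_0N^d,\qquad\|\rho_0\|_{L^2}\le C_0 .
\]
There exist $\kappa>0$, depending only on $d$, $V$ and $a$, and $C<\infty$, depending also on $C_0$, such that for all $N$
\begin{equation}\label{eq:main}
\sup_{t\ge0}\ \E\|\eta_t-\rho_t\|_{-1}\le C\big(\E\|\eta_0-\rho_0\|_{-1}+N^{-\kappa}\big).
\end{equation}
\end{proposition}

A few comments are in order. The convexity in \textbf{[H1]} is used in an essential way in Section~\ref{sec:corr}, where it makes $\cA$ a non-negative operator, and we do not treat non-convex potentials. The symmetry in \textbf{[H2]} only serves to make the effective mobility a scalar, so that \eqref{eq:pde} is a contraction in $H^{-1}$. It is not needed when $d=1$. Assumption \textbf{[H3]} does not require the system to start near local equilibrium. If it does start from $\bigotimes_x\mu_{\rho_0(x/N)}$ with $\rho_0$ Lipschitz, then \textbf{[H3]} holds and the first term on the right of \eqref{eq:main} is $O(N^{-1/2})$.

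\medskip

We now fix the notation for the proof. We may assume that $f_0$ is bounded, by truncating it and passing to the limit in \eqref{eq:main}. In this section $\E$ is the expectation under $f_t\mu$. For a function $h$ of the sites or of the bonds, $\av h$ is the sum of its values divided by $N^d$, and $\|h\|=(\E\av{h^2})^{1/2}$. The symbol $\nabla$ applied to a lattice function is the discrete gradient. We introduce the thermodynamic force and the entropy dissipation,
\[
\zeta_b=ND_b\log f_t,\qquad I(t)=\|\zeta\|^2,\qquad\cI=1+I .
\]
The decay of the entropy and the entropy inequality give
\begin{equation}\label{eq:diss}
\int_0^\infty I(t)\,dt\le C_0/a_-,\qquad\sup_{t\ge0}\|\eta\|\lesssim1 .
\end{equation}
In particular \eqref{eq:main} is trivial for bounded $N$, and we assume that $N$ is large. For a Lipschitz function $X(t,\eta)$ and almost every $t$,
\begin{align}
\frac d{dt}\E X&=\E\,\partial_tX-N\sum_b\E[a_b\zeta_bD_bX],\label{eq:evol}\\
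\E[X\zeta_b]&=N\,\E\big[X\,(V'(\eta_{x+e_i})-V'(\eta_x))-D_bX\big],\qquad b=(x,i).\label{eq:ibp}
\end{align}

Let $\eps=N^{-1/4}$, $n=\lfloor\eps N\rfloor$ and $Q=\Lambda_n$, and let $k$ be the uniform probability on $Q$. The coarse-grained density and chemical potential are
\[
Y=k*\eta,\qquad\chi=k*k*V'(\eta),\qquad\widetilde Y=\lambda^{-1}(\chi).
\]
The proof of Proposition~\ref{prop:main} requires two lemmas.

\subsection{Local equilibrium}

\begin{lemma}\label{lem:le}
For almost every $t$,
\begin{equation}\label{eq:le1}
\|N\nabla\chi\|\lesssim\cI^{1/2},\qquad\|Y-\widetilde Y\|+\max_{z\in\Lambda_{2n}}\|Y_{\cdot+z}-Y\|\lesssim\eps\,\cI^{1/2}.
\end{equation}
Let moreover $8\ell\le n$, and let $\Xi(\eta,u)$ be a measurable function with values in $[0,A]$, of range $2\ell$ in $\eta$ and $A$-Lipschitz in $u$. Then
\begin{equation}\label{eq:le2}
\E\av{\Xi(\eta_{x+\cdot},Y_x)}\le\sup_u\E_u\Xi(\cdot,u)+CA\,\ell^{d/2}\eps\,\cI^{1/2}.
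\end{equation}
\end{lemma}

\begin{proof}
Let $\nu_x$ be the conditional law of the spins in $x+Q$, given $Y_x$ and the spins outside $x+Q$. We use the logarithmic Sobolev inequality for $\mu_{Q,y}$, and the discrete Poincar\'e inequality $\sum_{z\in Q}(p_z-\bar p)^2\lesssim n^2\sum_{b\subset Q}(\nabla p)_b^2$ to bound the tangential gradient. This gives
\[
\E\av{H(\nu_x|\mu_{Q,Y_x})}\lesssim\eps^2|Q|\,I .
\]
Let $Q'$ be $Q$ minus one corner $z_0$. Given $Y_x=y$, the spin at $z_0$ is an affine function of the others. Let $\nu_x'$ be the marginal of $\nu_x$ on $Q'$, and $p_y$ the density of one spin under $\mu_y$. The marginal of $\mu_{Q,y}$ on $Q'$ has density $p_y(\eta_{z_0})/p_y^{*|Q|}(|Q|y)$ with respect to $\mu_y$. A log-concave density on $\R$ with variance $\sigma^2$ is at most $1/\sigma$ everywhere, and at least $1/(8\sigma)$ at its mean \cite[Lemma 5.5]{LV}. The above ratio is therefore at most $C|Q|^{1/2}$, and
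\begin{equation}\label{eq:ent}
\frac1{|Q|}\,\E\av{H(\nu_x'|\mu_{Y_x})}\lesssim\eps^2I+\frac{\log n}{|Q|}\lesssim\eps^2\cI .
\end{equation}

Consider $|Q|^{-1}\sum_{z\in Q}V'(\eta_z)-\lambda(y)$ as a function of the spins in $Q'$. Its partial derivatives are $O(1/|Q|)$, so it is $C|Q|^{-1/2}$-Lipschitz. By \eqref{eq:basic}, its mean square under $\mu_y$ is $O(1/|Q|)$. Talagrand's inequality and \eqref{eq:ent} then yield
\begin{equation}\label{eq:force}
\|k*V'(\eta)-\lambda(Y)\|\lesssim\eps\,\cI^{1/2}.
\end{equation}

Next, let $(w_b)$ be real weights, and define $(g_z)$ by $\sum_bw_bD_b=\sum_zg_z\partial_z$. We apply \eqref{eq:ibp} to $X_x=\sum_zg_zV'(\eta_{x+z})$ and sum over the bonds $b+x$ with the weights $w_b$. This gives
\[
\E X_x^2\le\frac1N\,\E\Big[X_x\sum_bw_b\zeta_{b+x}\Big]+c_+|g|_2^2,\qquad\text{hence}\qquad\|X\|\lesssim\frac{|w|_1}N\,I^{1/2}+|g|_2 .
\]
For $X=\nabla_i\chi$ we can take $|w|_1=1$ and $|g|_2\lesssim n^{-1-d/2}\lesssim1/N$. This proves the first bound of \eqref{eq:le1}. For $X=k*V'(\eta)-\chi$ we can take $|w|_1\lesssim n$ and $|g|_2\lesssim n^{-d/2}\lesssim\eps$. Together with \eqref{eq:force}, this gives $\|Y-\widetilde Y\|\lesssim\eps\cI^{1/2}$. The bound on the increments of $Y$ follows from these two estimates.

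We turn to \eqref{eq:le2}. For $z\in\Lambda_{n-2\ell-1}$, the left-hand side is equal to $\E\av{\Xi(\eta_{x+z+\cdot},Y_{x+z})}$. By \eqref{eq:le1}, we may replace $Y_{x+z}$ by $Y_x$ at a cost $CA\eps\cI^{1/2}$. The boxes $z+\Lambda_{2\ell}$ are contained in $Q'$, and split into $|\Lambda_{2\ell}|$ families of disjoint boxes. Since $\mu_y$ is a product measure, the relative entropies of the marginals of $\nu_x'$ on these boxes add up to at most $|\Lambda_{2\ell}|\,H(\nu_x'|\mu_{Y_x})$. We average over $z$, and conclude by Pinsker's inequality and \eqref{eq:ent}.
\end{proof}

\subsection{A closed expression for the current}

The microscopic current is $-a\zeta$. We show that it can be replaced by $-N\nabla\Phi(\widetilde Y)$, up to a time derivative and an error controlled by the dissipation.

\begin{lemma}\label{lem:closure}
There is $\kappa_0>0$ with the following property. Let $G^i_x(t,\eta)$ be Lipschitz functions such that, for some $\Gamma>0$,
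\begin{equation}\label{eq:G}
|G^i_x|+|\partial_tG^i_x|+N|\nabla G^i|+N^{d+1}|D_bG^i_x|\le\Gamma .
\end{equation}
We view $G$ as a function of the bond $(x,i)$. Then there is a Lipschitz function $\cF(t,\eta)$ with $|\cF|\lesssim\Gamma N^{-\kappa_0}$ such that, for almost every $t$,
\[
\Big|\E\av{a\zeta\,G}-\frac d{dt}\E\cF-\E\av{G\,N\nabla\Phi(\widetilde Y)}\Big|\lesssim\Gamma N^{-\kappa_0}\,\cI .
\]
\end{lemma}

\begin{proof}
Let $\ell$ be a small power of $N$, and let $\delta=\ell^{-q}$. Both exponents are fixed below. For $j\in\Z$, let $F^{ij}$, $J^{ij}$ and $\Theta^{ij}$ be given by Proposition~\ref{prop:box} at the density $j\delta$. They all have range $2\ell$. Let $(\vartheta_j)$ be the piecewise linear partition of unity associated with the grid $\delta\Z$, and set
\[
\widehat m=\sum_jm(j\delta)\,\vartheta_j,\qquad w_x^{ij}=G^i_x\,\vartheta_j(Y_x),\qquad
\cF=\frac1{N^{d+1}\beta}\sum_{x,i,j}w_x^{ij}\,\tau_xF^{ij}.
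\]
Then $|\cF|+|\partial_t\cF|\lesssim\Gamma\ell^C/N$.

We apply \eqref{eq:evol} to $\cF$. Since $\sum_x|D_bY_x|\lesssim1/n$, the terms in which $D_b$ falls on the weights $w$ contribute $O(\Gamma\ell^CI^{1/2}/n)$. In $\E\av{a\zeta G}$, we replace $G$ by its average over $\beta$ neighbouring sites, at a cost $O(\Gamma\ell I^{1/2}/N)$. Using $a(\mathbf e^i+DF^{ij})=\Theta^{ij}+m(j\delta)\mathbf e^i$, we arrive at
\begin{equation}\label{eq:split}
\E\av{a\zeta\,G}-\frac d{dt}\E\cF=T_1+T_2+O(\Gamma\ell^C\eps\,\cI),
\end{equation}
where, with $W^i_x=G^i_x\,\widehat m(Y_x)$,
\[
T_1=\frac1\beta\,\E\Big\langle\sum_{i,j}w_x^{ij}\sum_{b\in\cB}\zeta_{b+x}\,\tau_x\Theta_b^{ij}\Big\rangle,\qquad
T_2=\frac1\beta\,\E\Big\langle\sum_iW^i_x\sum_{b\in\cB}\mathbf e^i_b\,\zeta_{b+x}\Big\rangle .
\]

Let us first bound $T_1$. Write $\Lambda=\Lambda_{2\ell}$. We condition on the spins outside $x+\Lambda$ and on the average $y$ of those inside. These data determine $Y_x$, because $\Lambda\subset Q$. We replace $G_x$ by its value at the configuration in which all spins of $x+\Lambda$ are set to $y$. By \eqref{eq:G} this changes $G_x$ by at most $C\Gamma\ell N^{-d-1}\sum_{z\in x+\Lambda}|\eta_z|$, and hence $T_1$ by $O(\Gamma\ell^CI^{1/2}/N)$. The weights are now measurable with respect to the conditioning.

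Let $g^2$ be the conditional density with respect to $\mu_{\Lambda,y}$, and set
\[
\bar g=\int g\,d\mu_{\Lambda,y}\le1,\qquad\mathcal D_x=\sum_{b\subset\Lambda}\int(D_bg)^2\,d\mu_{\Lambda,y},\qquad\text{so that}\qquad\E\av{\mathcal D_x}\lesssim\frac{\beta I}{N^2}.
\]
The conditional expectation of $\sum_b\zeta_{b+x}\tau_x\Theta_b^{ij}$ is
\begin{equation}\label{eq:cond}
2N\bar g\int\Theta^{ij}\cdot Dg\,d\mu_{\Lambda,y}+2N\int(g-\bar g)\,\Theta^{ij}\cdot Dg\,d\mu_{\Lambda,y}.
\end{equation}
By the Poincar\'e inequality and the bound $\sup|\Theta^{ij}|\lesssim\ell^C$, the second term is $O(N\ell^C\mathcal D_x)$.

To handle the first term, note that the $D_b$, $b\in\cB$, vanish on functions of $y$. Testing the cycle $J^{ij}$ against products of such functions with a countable dense family of smooth functions, we see that, for almost every $y$, $J^{ij}$ is orthogonal to all gradients in $L^2(\mu_{\Lambda,y})$. The first term of \eqref{eq:cond} is thus at most $2N(\beta\,\Xi^{ij}(y)\,\mathcal D_x)^{1/2}$ in absolute value, where
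\[
\Xi^{ij}(y)=\frac1\beta\min\Big\{\int|\Theta^{ij}-J^{ij}|^2\,d\mu_{\Lambda,y},\ \sup|\Theta^{ij}|^2\Big\}\lesssim\ell^C .
\]
By Proposition~\ref{prop:box}, $\E_{j\delta}\Xi^{ij}\lesssim\ell^{-\alpha}$. For $|u-j\delta|\le\delta$, the total variation bound gives $\E_u\Xi^{ij}\lesssim\ell^{-\alpha}+\ell^C\delta$, with an exponent $C$ which does not depend on $q$. We fix $q$ so large that the right-hand side is $O(\ell^{-\alpha})$. We then apply \eqref{eq:le2} to $\Xi(\eta,u)=\sum_{i,j}\vartheta_j(u)\,\Xi^{ij}(y)$, with $A=C\ell^C$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:T1}
|T_1|\lesssim\Gamma\big(\ell^{-\alpha}+\ell^C\eps\,\cI^{1/2}\big)^{1/2}I^{1/2}+\Gamma\ell^C\,\cI/N\lesssim\Gamma\big(\ell^{-\alpha/2}+\ell^C\eps^{1/2}\big)\,\cI .
\end{equation}

We now consider $T_2$. The function $\widehat m$ is $C/\delta$-Lipschitz. By \eqref{eq:le1} and \eqref{eq:G}, $\|W_{\cdot+z}-W\|\lesssim\Gamma\ell^C\eps\cI^{1/2}$ for $z\in\Lambda_{2n}$. We may therefore change the averaging kernel:
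\[
T_2=\E\av{(k*k*W)\,\zeta}+O(\Gamma\ell^C\eps\,\cI).
\]
We integrate by parts with \eqref{eq:ibp}. The term containing $D_b$ is negligible, since
\[
N\,|D_b(k*k*W^i)_x|\lesssim\Gamma N^{-d}+\Gamma\delta^{-1}Nn^{-d-1}\lesssim\Gamma\ell^C\eps .
\]
Hence $T_2=\E\av{W\,N\nabla\chi}+O(\Gamma\ell^C\eps\cI)$.

The derivative of $\Phi\circ\lambda^{-1}$ is $m\circ\lambda^{-1}$. By the mean value theorem, $\nabla_i\Phi(\widetilde Y)_x=m(Y')\,\nabla_i\chi_x$ for some $Y'$ between $\widetilde Y_x$ and $\widetilde Y_{x+e_i}$. Corollary~\ref{cor:m} and \eqref{eq:le1} give $\|\widehat m(Y)-m(Y')\|\lesssim\delta^\gamma+(\eps\cI^{1/2})^\gamma$, and thus
\begin{equation}\label{eq:T2}
\Big|T_2-\E\av{G\,N\nabla\Phi(\widetilde Y)}\Big|\lesssim\Gamma\big(\delta^\gamma+\eps^\gamma+\ell^C\eps\big)\,\cI .
\end{equation}
The lemma follows from \eqref{eq:split}, \eqref{eq:T1} and \eqref{eq:T2}, once $\ell$ is a sufficiently small power of $N$.
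\end{proof}

\subsection{Proof of the main estimate}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $K$ be a small power of $N$, with $K^2\eps\le1$, and let $\Pi$ be the projection of $L^2(\T^d)$ on the Fourier modes $|p|\le K$. We set
\[
w=\Pi(\eta-\rho_t),\qquad M=\int_{\T^d}w,\qquad\psi=(-\Delta)^{-1}(w-M),\qquad\Psi=\big(K^{-2}+\|w\|_{-1}^2\big)^{1/2}.
\]
The mass defect $M$ is constant along trajectories. Let $\bar\psi_x$ be the average of $\psi$ over the cell of $x$. Then
\[
D_{(x,i)}\Psi=N^{-d-1}G^i_x,\qquad G^i_x=N(\bar\psi_{x+e_i}-\bar\psi_x)/\Psi .
\]
We have $\Psi\ge1/K$ and $\|\psi\|_{C^3}\lesssim K^C\Psi$. Moreover $|D_b\hat w(p)|\lesssim KN^{-d-1}$, and $|\partial_t\hat w(p)|\lesssim K^2$ by \eqref{eq:pde} and \eqref{eq:rho}. Hence \eqref{eq:G} holds with $\Gamma=CK^C$. Let $\cF$ be given by Lemma~\ref{lem:closure}.

By \eqref{eq:evol} and \eqref{eq:pde},
\[
\frac d{dt}\E\Psi=-\E\av{a\zeta\,G}+\E\Big[\frac1\Psi\int(w-M)\,\Phi(\rho_t)\Big].
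\]
A summation by parts and a Taylor expansion of $\psi$ show that
\[
\E\av{G\,N\nabla\Phi(\widetilde Y)}=\E\Big[\frac1\Psi\int(w-M)\,\Phi(\widetilde Y)\Big]+O\big(K^C\cI/N\big),
\]
where $\widetilde Y$ is seen as a step function. We fix the exponent of $K$ so small that this error, the error of Lemma~\ref{lem:closure} and $|\cF|$ are $O(\cI/K)$, $O(\cI/K)$ and $O(1/K)$ respectively. Then
\begin{equation}\label{eq:gron}
\frac d{dt}\E[\Psi+\cF]\le-\E\Big[\frac1\Psi\int(w-M)\big(\Phi(\widetilde Y)-\Phi(\rho_t)\big)\Big]+\frac{C\,\cI}K .
\end{equation}

Write $\widetilde Y-\rho_t=w+s$, with
\[
s=(1-\Pi)(\widetilde Y-\rho_t)+\Pi(\widetilde Y-Y)+\Pi(k*\eta-\eta).
\]
Comparing $\widetilde Y$ with its multilinear interpolant, we bound the $L^2$ norm of the first term by $CK^{-1}(\|N\nabla\widetilde Y\|_{L^2}+\|\nabla\rho_t\|_{L^2})$. The third term is at most $CK\eps\|\eta\|_{L^2}$. By \eqref{eq:diss} and \eqref{eq:le1},
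\[
\E\|s\|_{L^2}^2\lesssim K^{-2}\big(\cI+\|\nabla\rho_t\|_{L^2}^2\big).
\]
Since $\Phi'$ is bounded above and below, Young's inequality gives
\[
\int(w-M)\big(\Phi(\widetilde Y)-\Phi(\rho_t)\big)\ge c\|w\|_{L^2}^2-C\big(M^2+\|s\|_{L^2}^2\big).
\]
We also have $\|w\|_{L^2}^2\ge\Psi^2-K^{-2}$ and $\Psi\ge\max(1/K,|M|)$. Inserting these bounds in \eqref{eq:gron}, we find that $y(t)=\E[\Psi+\cF]$ satisfies
\[
y'\le-cy+C\,\E|M|+\frac CK\big(1+I+\|\nabla\rho_t\|_{L^2}^2\big).
\]
By \eqref{eq:rho} and \eqref{eq:diss}, $I+\|\nabla\rho_t\|_{L^2}^2$ has a bounded integral over $(0,\infty)$. Gronwall's lemma then gives
\[
\sup_{t\ge0}\E\|w\|_{-1}\lesssim\E\|\eta_0-\rho_0\|_{-1}+\frac1K .
\]
Finally, $\E\|(1-\Pi)(\eta_t-\rho_t)\|_{-1}\lesssim1/K$, again by \eqref{eq:rho} and \eqref{eq:diss}. Since $K$ is a positive power of $N$, this proves \eqref{eq:main}.
\end{proof}

\begin{thebibliography}{99}

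\bibitem{AD} S.~Armstrong and P.~Dario, Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models, arXiv:2203.14926.

\bibitem{AS} S.~Armstrong and C.~Smart, Quantitative stochastic homogenization of convex integral functionals, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).

\bibitem{BGL} D.~Bakry, I.~Gentil and M.~Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{Br} H.~Br\'ezis, Monotonicity methods in Hilbert spaces and some applications to nonlinear partial differential equations, in \emph{Contributions to Nonlinear Functional Analysis}, Academic Press, 1971.

\bibitem{CY} C.-C.~Chang and H.-T.~Yau, Fluctuations of one dimensional Ginzburg--Landau models in nonequilibrium, \emph{Comm. Math. Phys.} 145 (1992).

\bibitem{DMOW} D.~Dizdar, G.~Menz, F.~Otto and T.~Wu, The quantitative hydrodynamic limit of the Kawasaki dynamics, arXiv:1807.09850.

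\bibitem{FGW} T.~Funaki, C.~Gu and H.~Wang, Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process, arXiv:2404.12234.

\bibitem{FS} T.~Funaki and H.~Spohn, Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model, \emph{Comm. Math. Phys.} 185 (1997).

\bibitem{FUY} T.~Funaki, K.~Uchiyama and H.-T.~Yau, Hydrodynamic limit for lattice gas reversible under Bernoulli measures, in \emph{Nonlinear Stochastic PDEs}, IMA Vol. Math. Appl. 77, Springer, 1996.

\bibitem{GGM} A.~Giunti, C.~Gu and J.-C.~Mourrat, Quantitative homogenization of interacting particle systems, \emph{Ann. Probab.} 50 (2022).

\bibitem{GOVW} N.~Grunewald, F.~Otto, C.~Villani and M.~Westdickenberg, A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 45 (2009).

\bibitem{GMN} C.~Gu, J.-C.~Mourrat and M.~Nitzschner, Quantitative equilibrium fluctuations for interacting particle systems, arXiv:2401.10080.

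\bibitem{GPV} M.~Z.~Guo, G.~C.~Papanicolaou and S.~R.~S.~Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, \emph{Comm. Math. Phys.} 118 (1988).

\bibitem{HS} B.~Helffer and J.~Sj\"ostrand, On the correlation for Kac-like models in the convex case, \emph{J. Stat. Phys.} 74 (1994).

\bibitem{HoS} R.~Holley and D.~Stroock, In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state, \emph{Comm. Math. Phys.} 55 (1977).

\bibitem{KL} C.~Kipnis and C.~Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.

\bibitem{LL} F.~Legoll and T.~Leli\`evre, Effective dynamics using conditional expectations, \emph{Nonlinearity} 23 (2010).

\bibitem{LV} L.~Lov\'asz and S.~Vempala, The geometry of logconcave functions and sampling algorithms, \emph{Random Structures Algorithms} 30 (2007).

\bibitem{MS} H.~Moulinec and P.~Suquet, A numerical method for computing the overall response of nonlinear composites with complex microstructure, \emph{Comput. Methods Appl. Mech. Engrg.} 157 (1998).

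\bibitem{NS} A.~Naddaf and T.~Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field, \emph{Comm. Math. Phys.} 183 (1997).

\bibitem{Q} J.~Quastel, Diffusion of color in the simple exclusion process, \emph{Comm. Pure Appl. Math.} 45 (1992).

\bibitem{V} S.~R.~S.~Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions II, in \emph{Asymptotic Problems in Probability Theory: Stochastic Models and Diffusions on Fractals}, Pitman Res. Notes Math. Ser. 283, 1993.

\bibitem{VY} S.~R.~S.~Varadhan and H.-T.~Yau, Diffusive limit of lattice gas with mixing conditions, \emph{Asian J. Math.} 1 (1997).

\end{thebibliography}

\end{document}
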